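\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calJ}{{\mathcal J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{t1}{Theorem 1}
\newtheorem*{t2}{Theorem 2}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Stable Singular Continuous Spectrum]{Simple Singular Continuous Spectrum\\ That Is Stable Under Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

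\begin{abstract}
We construct ergodic magnetic Schr\"odinger operators on $\bbZ^2$ with an interval of simple, purely singular continuous spectrum that survives every sufficiently small bounded change of the potential, the hopping, and the magnetic field, and in particular survives i.i.d.\ disorder.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A theorem of Kac \cite{Kac} from 1963 says that the singular spectrum of a Schr\"odinger operator on the line has multiplicity one. Gilbert \cite{Gil} derived this from subordinacy theory, and Simon \cite{S05} from the Aronszajn--Donoghue theorem on rank one perturbations. Jak\v{s}i\'c and Last \cite{JL} then found a version for random operators in any dimension. A special case reads as follows.

\begin{t1}
Let $A$ be a bounded selfadjoint nearest neighbor operator on $\ell^2(\bbZ^d)$ with nonvanishing hopping terms. Let $V$ be an i.i.d.\ potential with absolutely continuous law. Then almost surely the singular spectrum of $A+V$ is simple, and the cyclic subspace of $\delta_0$ contains the singular subspace.
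\end{t1}

The hard part of both theorems concerns singular continuous spectrum. It is natural to ask whether there is any. Can an ergodic operator of this kind have singular continuous spectrum after i.i.d.\ disorder is added?

Most of what is known points the other way. A small compact perturbation makes any selfadjoint operator pure point, by the Weyl--von Neumann theorem. On the line, an i.i.d.\ potential with a regular density does the same, however weak it is and whatever the bounded background \cite{DSS}. Pure point spectrum at every disorder was recently announced for the Anderson model on $\bbZ^2$ with the uniform law \cite{OAI}. Singular continuous spectrum is common in the sense of Baire \cite{S95}, but for random operators it is usually expected only at critical points; see \cite{AZ} for this belief and for a challenge to it in high dimension. The rigorous finite range examples with disorder that I know of are not ergodic operators on $\bbZ^d$. They use decaying randomness \cite{DSS,KLS}, or inhomogeneous graphs such as one-ended trees \cite{AW} and antitrees \cite{Sad}.

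We show that the answer is yes, and that no randomness is needed in the perturbation. Call the unit squares of $\bbZ^2$ \emph{faces}. For a bounded $U:\bbZ^2\to\bbR$ and $0<\eps\le\frac1{10}$, let $\calN(U,\eps)$ be the set of all selfadjoint nearest neighbor operators $H$ on $\ell^2(\bbZ^2)$ such that
\[
\abs{H(x,x)-U(x)}\le\eps,\qquad \bigl|\abs{H(x,y)}-1\bigr|\le\eps\quad\text{for neighbors }x,y,
\]
and such that the flux through every face is within $\eps$ of $2\pi/3$. The flux is the argument of the product of the four hopping terms, taken counterclockwise.

\begin{t2}
There are $\eps>0$, $\lambda<\infty$, and an interval $I$ of positive length with the following property. Let $T$ be any free ergodic action of $\bbZ^2$ on a standard probability space $(\Omega,\bbP)$. Then there is a measurable $f:\Omega\to\{0,20,\lambda\}$ such that, with $U_\omega(x)=f(T^x\omega)$, for a.e.\ $\omega$ and \emph{every} $H\in\calN(U_\omega,\eps)$:
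\begin{enumerate}
\item[(i)] $I\subset\sigma(H)$;
\item[(ii)] the spectrum of $H$ in $I$ is purely singular continuous, and is carried by a set of Hausdorff dimension zero;
\item[(iii)] the spectrum of $H$ in $I$ is simple.
\end{enumerate}
\end{t2}

{\it Remarks.} 1. No other singular spectral type can fill an interval in this stable way. Higher multiplicity is excluded by Theorem~1. Pure point spectrum is excluded by Theorem~1 together with \cite{DMS,Gor}, where it is shown that a generic rank one perturbation by a cyclic vector has no eigenvalues in the unperturbed spectrum.

2. The background $U_\omega$ is specially constructed and has long range dependence. The theorem does not decide whether the Anderson model with no background has singular continuous spectrum.

\medskip
The potential confines the particle to a tree of ever larger quantum Hall droplets, joined by tunnels. The tunnels force the spectrum to be singular, as in Simon--Spencer \cite{SS}. Eigenvalues are absent because the droplets grow faster than solutions can decay. This is the mechanism of sparse potentials \cite{Pea,SSt}, and Aizenman and Warzel \cite{AW} used it in the presence of disorder, with large regular trees in place of our droplets. What keeps solutions from decaying along a droplet, for every perturbation, is its one-way edge current. That idea is due to Halperin \cite{Hal} and underlies the proofs of absolutely continuous edge spectrum in \cite{DP,FGW}. Networks of such droplets go back to Chalker and Coddington \cite{CC}. Our main step is to turn current conservation into a Harnack inequality on the whole tree, valid at every energy in $I$. Simplicity then follows from a Wronskian argument at a single bond.

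Section~\ref{s2} treats straight edges and corners. Section~\ref{s3} constructs the potential, and Section~\ref{s4} proves the Harnack inequality. Theorem~2 is proved in Section~\ref{s5} and applied to random and quasiperiodic operators in Section~\ref{s6}.

\section{Edge Waves}\label{s2}

Distances in the plane are taken in the maximum norm $\abs{\,\cdot\,}$. We identify closed polygons with their sets of lattice points. Let $\zeta=e^{2\pi i/3}$ and
\[
(H_0\psi)(a,b)=\psi(a+1,b)+\psi(a-1,b)+\zeta^a\psi(a,b+1)+\zeta^{-a}\psi(a,b-1).
\]
This operator has flux $2\pi/3$. We write $H_G$ for its compression to $\ell^2(G)$, and $H_+$ when $G=\{a\ge1\}$. The \emph{current} of $\psi$ along a bond, for an operator $H$, is
\[
J(x,y)=\Ima\bigl(\overline{\psi(x)}\,H(x,y)\,\psi(y)\bigr)=-J(y,x).
\]
Gauge transformations preserve $\abs\psi$, currents, and fluxes. Translations and quarter turns of $\bbZ^2$ preserve our conditions on hopping and flux. If $H_i\in\calN(U_i,\eps_i)$ and $\eps_i\to0$, choose the gauge in which the horizontal hopping terms, and the vertical ones on $a=0$, are positive. Then each hopping term of $H_i$ converges to that of $H_0$. All limits below are taken in this gauge.

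Fourier transformation in $b$ turns $H_+$ into the family of Jacobi matrices $H_+(k)$ on $\ell^2(\bbN)$, $k\in\bbR/2\pi\bbZ$, with off-diagonal entries $1$ and diagonal entries $v_a=2\cos(k+2\pi a/3)$, $a\ge 1$. The following computation is standard; compare \cite{Hat}.

\begin{lemma}\label{L2.1}
Let $\sqrt3-1<E<2$. Then $E\notin\sigma(H_0)$, and $E\in\sigma(H_+(k))$ for exactly one $k=k_0$. There $E$ is a simple isolated eigenvalue, and its branch satisfies $E'(k_0)\ne0$.
\end{lemma}

\begin{proof}
The discriminant of the $3$-periodic Jacobi matrix is $E^3-6E-2\cos3k$. Since $E^3-6E<-4$, the number $E$ lies neither in $\sigma(H_0)$ nor in the essential spectrum of any $H_+(k)$.

The solution with $u_0=0$, $u_1=1$ is in $\ell^2$ exactly when $u_3=0$ and $\abs{u_4}<1$, that is, when
\[
(E-v_1)(E-v_2)=1,\qquad \abs{E-v_1}<1.
\]
With $c=2\cos k$, the equation reads $c^2+Ec+E^2-4=0$. Its left side is negative at $c=-2$ and positive at $c=2$. So it has exactly one root in $[-2,2]$, which is simple and interior. This gives two values $\pm k$, at which $v_1\ne v_2$. The change $k\mapsto-k$ exchanges $v_1$ and $v_2$, so exactly one of the two satisfies the inequality. Finally, differentiation gives $(2E+c)E'=2(E+2c)\sin k\ne0$.
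\end{proof}

By a \emph{corner} we mean a closed quadrant, or the complement of an open quadrant, with vertex in $\bbZ^2$. Up to translations, quarter turns, and gauge, there are only two corner operators $H_G$. They have countably many eigenvalues. Fix once and for all
\[
E_0\in(\sqrt3-1,2),\quad\text{not an eigenvalue of a corner operator.}
\]

\begin{lemma}\label{L2.2}
There are $\kappa,\eps_0>0$ with the following property. Let $G$ be a polygon, possibly unbounded, on which $U=0$. Let $H\in\calN(U,\eps_0)$ and $\abs{E-E_0}\le\eps_0$. If $H\psi=E\psi$ in the interior of $G$, then
\begin{equation}\label{2.1}
\abs{\psi(z)}\le2e^{-\kappa\dist(z,\partial G)}\sup_G\abs\psi,\qquad z\in G.
\end{equation}
\end{lemma}

\begin{proof}
By iteration, it is enough to find $R$ and $\eps_0$ such that $\abs{\psi(z)}\le\frac12\max_{\abs{z'-z}\le R}\abs{\psi(z')}$ whenever $\dist(z,\partial G)\ge R$. If there were none, letting $R\to\infty$ and $\eps_0\to0$ would give a nonzero bounded solution of $H_0\phi=E_0\phi$ on $\bbZ^2$. That is impossible because $E_0\notin\sigma(H_0)$.
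\end{proof}

The boundary of a half-plane or a corner consists of two rays. After a translation and a rotation, a given ray lies on $a=1$ with the domain on its right. The \emph{edge current} of $\phi$ on that ray is
\[
j=\lim_{R\to\infty}\ \lim_{b}\ \sum_{a=1}^RJ\bigl((a,b),(a,b+1)\bigr),
\]
where $b$ tends to infinity along the ray.

\begin{lemma}\label{L2.3}
There is $C_*\ge1$ with the following property. Let $G$ be a half-plane or a corner, and let $\phi$ be bounded on $G$ with $(H_G-E_0)\phi=\sigma\delta_y$. Here $y\in\partial G$, $\sigma\in\bbC$, and $\sigma=0$ if $G$ is a corner. Then both edge currents $j_1,j_2$ exist, and
\begin{equation}\label{2.2}
\norm\phi_\infty^2\le C_*(\abs{j_1}+\abs{j_2}).
\end{equation}
If $G$ is a half-plane, then also
\begin{equation}\label{2.3}
\abs{j_1}+\abs{j_2}\le C_*(\abs{\phi(y)}+\abs\sigma)^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be the normalized eigenvector of $H_+(k_0)$ at $E_0$, and put $e(a,b)=u_ae^{ik_0b}$. Since $u_1\neq0$, the wave $e$ vanishes nowhere on the boundary. Its edge current is
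\[
\sum_a\abs{u_a}^2\sin(k_0+2\pi a/3)=-\tfrac12E'(k_0)\neq0.
\]
Let $e_+=e\,1_{\{b\ge0\}}$, $e_-=e-e_+$, and $g=(H_+-E_0)e_+$. The function $g$ lives on the rows $b=-1,0$, and $\langle e,g\rangle=-iE'(k_0)\ne0$.

Suppose that $\sup_b\norm{\phi(\cdot,b)}_{\ell^2(\bbN)}<\infty$ and that $F=(H_+-E_0)\phi$ decays exponentially. We claim that
\begin{equation}\label{2.4}
\phi-\alpha_-e_--\alpha_+e_+\in\ell^2\quad\text{for some $\alpha_\pm$ with}\quad\alpha_+-\alpha_-=\beta:=\frac{\langle e,F\rangle}{\langle e,g\rangle},
\end{equation}
and that $\phi$ is a multiple of $e$ if $F=0$.

If $F=0$, the Fourier transform of $\phi$ is supported at $k_0$, by Lemma~\ref{L2.1}. So $e^{-ik_0b}\phi(\cdot,b)$ is a polynomial in $b$. Being bounded, it is constant, and hence a multiple of $u$. In general, $(H_+(k)-E_0)^{-1}$ is analytic except for a simple pole at $k_0$, whose residue is a multiple of the projection onto $u$. This residue annihilates the Fourier transform of $F-\beta g$ at $k_0$. Thus $(H_+-E_0)\phi_1=F-\beta g$ has a solution $\phi_1\in\ell^2$. The case $F=0$, applied to $\phi-\phi_1-\beta e_+$, gives \eqref{2.4}.

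Now let $\phi$ be as in the lemma. If $G$ is a half-plane, \eqref{2.1} shows that \eqref{2.4} applies, and the edge currents have moduli $\frac12\abs{E'(k_0)}\abs{\alpha_\pm}^2$. Consider the vector space of all pairs $(\phi,\sigma)$. Because $e(y)\ne0$, both $(\alpha_-,\alpha_+)$ and $(\phi(y),\sigma)$ are injective linear functions on this space. So it is finite dimensional, and \eqref{2.2} and \eqref{2.3} follow from the equivalence of norms.

If $G$ is a corner, multiply $\phi$ by the indicator function of the $45^\circ$ sector along one of the rays, and regard the product as a function on a half-plane. By \eqref{2.1}, this creates an exponentially decaying $F$. So on the $i$th sector $\phi$ is $\alpha_i$ times the edge wave, up to an $\ell^2$ error, and $\abs{j_i}=\frac12\abs{E'(k_0)}\abs{\alpha_i}^2$. Outside the two sectors $\phi$ decays exponentially. If $\alpha_1=\alpha_2=0$, then $\phi\in\ell^2(G)$, so $\phi=0$ by the choice of $E_0$. Again \eqref{2.2} follows from the equivalence of norms.
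\end{proof}

We now fix the constants
\begin{equation}\label{2.5}
C_1=\lceil\max(210,2C_*)\rceil,\qquad B=2C_1,\qquad A=B^9,\qquad K=A^3.
\end{equation}
Three parameters remain free: the barrier height $\lambda\ge20$, an integer $n_0\ge10$, and $\eps\le\min(\eps_0,\frac1{10})$. We put $I=[E_0-\eps,E_0+\eps]$.

\section{Construction of the Potential}\label{s3}

Let
\[
\ell_n=(n+n_0)!\quad(n\ge-1),\qquad L_n=10\,\ell_nA^{\ell_{n-1}}\quad(n\ge0).
\]
Note that $L_n\le A^{2\ell_{n-1}}$ and $\ell_0+\dots+\ell_n\le2\ell_n$. A \emph{square of level $n$} is an integer translate of $[0,L_n]^2$. A square of level $n-1$ is a \emph{child} of a square $Q$ of level $n$ if it lies in $Q$ at distance at least $100\ell_n$ from $\partial Q$. A family of squares is a \emph{hierarchy} if:
\begin{enumerate}
\item[(a)] distinct members of level $n$ are at least $200\ell_{n+1}$ apart;
\item[(b)] every member is a child of a member;
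\item[(c)] for all large $n$ a member $Q_n$ of level $n$ contains the origin, and for infinitely many $n$ it has at least $A^{\ell_{n-1}}$ children in the family.
\end{enumerate}
The $Q_n$ then increase to the whole plane, and every member descends from one of them.

\begin{lemma}\label{L3.1}
Given $T$ as in Theorem~2, one can assign a hierarchy to a.e.\ $\omega$, measurably and covariantly under translations.
\end{lemma}

\begin{proof}
Let $F_n=[-100\ell_{n+1},L_n+100\ell_{n+1}]^2\cap\bbZ^2$. The Rokhlin lemma for $\bbZ^2$ \cite{Con,KW} gives a set $\Omega_n$ whose translates $T^x\Omega_n$, $x\in F_n$, are disjoint and have total measure at least $1-2^{-n}$. Call the squares $x+[0,L_n]^2$ with $T^x\omega\in\Omega_n$ candidates. Keep those candidates that have an infinite line of ancestors among the candidates. Then (a) and (b) hold.

Consider the event that the origin lies in a candidate $Q_n$ of level $n$, at distance at least $L_{n-1}+100\ell_n$ from $\partial Q_n$. It fails with probability at most $2^{-n}+C(L_{n-1}+\ell_{n+1})/L_n$, which is summable. So almost surely $Q_{n-1}$ is a child of $Q_n$ for all large $n$, and these squares are kept together with all their children.

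By stationarity, the expected fraction of $Q_n$ not covered by its children is the probability that the origin lies in $Q_n$ but in none of them. This tends to zero. So almost surely the children cover half of $Q_n$ for infinitely many $n$. For such $n$ their number is at least $\frac12(L_n+1)^2/(L_{n-1}+1)^2\ge A^{\ell_{n-1}}$.
\end{proof}

Everything else is deterministic. Fix a hierarchy. The \emph{port} of a square is the midpoint of its left side. For a member $Q$ of level $n$, write $w=\ell_n$ and $\ell=\ell_{n-1}$, and divide $Q$ into square cells of side $10w$. For each child $Q'$ of $Q$ define the following sets.
\begin{itemize}
\item Its \emph{hole} is the interior of the smallest rectangle of cells that contains the $10w$-neighborhood of $Q'$.
\item Its \emph{slit} is the vertical strip of width $2w$, without its two vertical sides, along the center line of the leftmost column of cells of the hole. It runs down from the hole until it opens into another hole or into the exterior of $Q$.
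\item Its \emph{pier} is the closed rectangle of height $2w$, centered on the horizontal line through the port of $Q'$, that extends from the left side of the hole to distance $\ell$ from $Q'$.
\item Its \emph{tunnel} consists of the $\ell-1$ sites of that line between the pier and the port of $Q'$.
\end{itemize}
The \emph{droplet} $D$ of $Q$ is obtained from $Q$ by removing the holes and slits and adding the piers. At level $0$ it is $Q$ itself. The slits join the holes and the exterior of $Q$ in a tree. Hence $D$ is a connected, simply connected polygon. Its nonadjacent sides are at least $2w$ apart.

The \emph{mouths} of $D$ are its sites adjacent to tunnels, namely the port of $Q$ and the midpoints of the ends of the piers. They are at distance at least $w$ from each other and from the vertices of $D$. Let $S$ be the union of all droplets and tunnels, and set
\begin{equation}\label{3.1}
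U=0\ \text{ on droplets},\qquad U=20\ \text{ on tunnels},\qquad U=\lambda\ \text{ off }S.
\end{equation}
The construction commutes with translations. So for the hierarchies of Lemma~\ref{L3.1} it gives $U_\omega(x)=f(T^x\omega)$, with $f(\omega)=U_\omega(0)$.

Contract each droplet to a single \emph{node}, and regard each tunnel site as a node. This turns $S$ into a tree. Let $d$ be its graph distance, and let $[x]$ be the node of $x\in S$. Every node in a member of level $n$ is within $d$-distance $2\ell_{n-1}$ of the droplet of that member.

\begin{lemma}\label{L3.2}
For $x,y\in S$ we have $d([x],[y])\le4\abs{x-y}$.
\end{lemma}

\begin{proof}
Let $n$ be the level of the smallest member containing $x$ and $y$. Then $d([x],[y])\le4\ell_{n-1}$, so we may assume $\abs{x-y}<\ell_{n-1}$. Either both points then lie in the droplet of that member, or one lies on a tunnel and the other on the same tunnel or in one of the two droplets it joins. In these cases $d([x],[y])$ is at most the horizontal distance between $x$ and $y$.
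\end{proof}

\section{A Harnack Inequality}\label{s4}

Let $H\in\calN(U,\eps)$ and $E\in I$. Call $\psi$ \emph{admissible} if $\abs{\psi(z)}\le C(1+\abs z)^2$ for some $C$, and $H\psi=E\psi$ except possibly at one site $y_*$. If there is such a site, we require that it be the midpoint of the right side of a member, and that $\overline{\psi(y_*)}\,((H-E)\psi)(y_*)$ be real. This exception is needed only to prove $I\subset\sigma(H)$.

For a droplet $D$ let $h(D)=\max_D\abs\psi$. For a tunnel site $x$ let $h(x)$ be the maximum of $\abs\psi$ over $x$ and its two horizontal neighbors.

\begin{theorem}\label{T4.1}
If $\lambda$, $n_0$, and $1/\eps$ are large enough, then for every hierarchy, every $H\in\calN(U,\eps)$, every $E\in I$, and every admissible $\psi$,
\begin{equation}\label{4.1}
h(u)\le B^{d(u,v)}h(v)\qquad\text{for all nodes }u,v.
\end{equation}
Moreover, if $y$ is a mouth of a droplet $D$ and $x$ is the adjacent tunnel site, then
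\begin{equation}\label{4.2}
h(D)\le2C_*(\abs{\psi(x)}+\abs{\psi(y)}),\qquad\abs{J(x,y)}\le\tfrac18(\abs{\psi(x)}+\abs{\psi(y)})^2.
\end{equation}
\end{theorem}

The barriers are finite, so each droplet feels all the others, and $\psi$ may be far larger on those. We therefore first measure all errors against the envelope
\[
m(v)=\sup_uK^{-d(u,v)}h(u),\qquad\text{which satisfies}\quad m(u)\le K^{d(u,v)}m(v).
\]
It is finite. Indeed, for large $n$ a node $u$ in $Q_{n+1}\setminus Q_n$ either has $d(u,v)\ge\ell_n$, or lies on the tunnel of $Q_n$ and has $d(u,v)\ge\ell_{n-1}$. In both cases there is a $j$ with $d(u,v)\ge\ell_{j-1}$ and $h(u)\le CL_j^2\le C'K^{\ell_{j-1}}$.

Let $r(z)=\dist(z,S)$ and $\theta=10K^4/\lambda$, and assume $\theta<1$. At $z\notin S$ the equation bounds $\abs{\psi(z)}$ by $10/\lambda$ times the maximum of $\abs\psi$ over the neighbors of $z$. Iterating this and using the polynomial bound on $\psi$, we get $\abs{\psi(z)}\le\sup_{y\in S}(10/\lambda)^{\abs{z-y}}\abs{\psi(y)}$. By Lemma~\ref{L3.2}, $\abs{\psi(y)}\le K^{4\abs{y-z}+4\abs{z-x}}m([x])$ for any $x\in S$. Hence
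\begin{equation}\label{4.3}
\abs{\psi(z)}\le\theta^{r(z)}K^{4\abs{z-x}}\,m([x])\qquad(z\in\bbZ^2,\ x\in S).
\end{equation}

The current of an admissible $\psi$ satisfies $\sum_yJ(x,y)=0$ at every $x$. So it has a \emph{stream function} $\Phi$. This is a real function on faces whose jump across each bond is the current along that bond. The next lemma says that the current circulating along the boundary of a droplet is nearly the same everywhere on that boundary.

\begin{lemma}\label{L4.2}
Let $\eta>0$. If $\lambda$ and $n_0$ are large enough, then for each admissible $\psi$ and each droplet $D$ there are numbers $\Phi_{\rm out}$ and $\Phi_{\rm in}$ such that
\begin{equation}\label{4.4}
\abs{\Phi(F)-\Phi_{\rm out}}\le\eta\,m(D)^2
\end{equation}
for every face $F$ outside $D$ that touches $D$, and
\begin{equation}\label{4.5}
\abs{\Phi(F)-\Phi_{\rm in}}\le\bigl(Ce^{-\kappa\dist(F,\partial D)}+\eta\bigr)m(D)^2
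\end{equation}
for every face $F$ in $D$. Here $C$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
Let $D$ be the droplet of $Q$, of level $n$. Put $w=\ell_n$, $\ell=\ell_{n-1}$, and $s=\ell/4$. We may assume $m(D)=1$.

The faces of $D$ at distance at least $w/2$ from $\partial D$ form a connected set. By \eqref{2.1}, the oscillation of $\Phi$ on this set is at most
\[
CL_n^2e^{-\kappa w}\le C\exp\bigl(-\ell\,[\kappa(n+n_0)-4\log A]\bigr),
\]
which is less than $\eta$ if $n_0$ is large. Let $\Phi_{\rm in}$ be one of the values of $\Phi$ there. Any other face of $D$ is joined to this set by a path of faces along which the distance to $\partial D$ grows by one at least every second step. Summing the currents across this path with \eqref{2.1} gives \eqref{4.5}.

Let $P$ be the union of $D$, the children of $Q$, and the segments along their tunnels. It is connected and simply connected, and all passages in its complement have width at least $4s$. So the faces whose centers are at distance $s+\frac12$ from $P$ form a single closed path. The tunnel of $Q$ itself crosses this path once. Delete the faces whose centers are closer than $s+\frac12$ to that tunnel. What remains is a connected arc $\Gamma$ of at most $4L_n^2$ faces.

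Every vertex $z$ of a face of $\Gamma$ has $r(z)\ge s$ and is within $2\ell$ of some $x\in S\cap Q$. Since $m([x])\le K^{2\ell}$, \eqref{4.3} gives $\abs{\psi(z)}\le\theta^{\ell/4}K^{10\ell}$. The oscillation of $\Phi$ on $\Gamma$ is therefore at most
\[
8L_n^2\,\theta^{\ell/2}K^{20\ell}\le8\,(A^4K^{20}\theta^{1/2})^\ell.
\]
Let $\Phi_{\rm out}$ be one of the values of $\Phi$ on $\Gamma$.

Now start from a face outside $D$ that touches $D$, and move straight away from $D$. Near a tunnel or a perpendicular side of $D$, alternate such steps with steps away from that obstacle. The distance to $S$ then grows by one at least every second step, until we reach $\Gamma$. The endpoints $z,z'$ of the $j$th bond crossed are within $j+1$ of $D$ and satisfy $r(z)+r(z')\ge j/2$. By \eqref{4.3}, $\Phi$ changes along the way by at most $2\sum_{j\ge1}\theta^{j/2}K^{8(j+1)}$. This bound and the previous one tend to zero as $\lambda\to\infty$, uniformly in $n$ and $n_0$. That proves \eqref{4.4}.
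\end{proof}

\begin{lemma}\label{L4.3}
Let $\eta>0$. If $\lambda$, $n_0$, and $1/\eps$ are large enough, then for each admissible $\psi$, each droplet $D$, and each mouth $y$ of $D$ with adjacent tunnel site $x$,
\begin{equation}\label{4.6}
h(D)\le C_*(\abs{\psi(x)}+\abs{\psi(y)})+\eta\,m(D).
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\psi_i,D_i,x_i,y_i$, with $m(D_i)=1$, along which $\lambda$, $n_0$, and $1/\eps$ tend to infinity. Lemma~\ref{L4.2} holds for them with errors $\eta_i\to0$. Applying it to two adjacent faces on opposite sides of $\partial D_i$ shows that $\Phi_{\rm in}-\Phi_{\rm out}$ stays bounded. Pass to a subsequence along which
\[
\Phi_{\rm in}-\Phi_{\rm out}\to\calJ,\qquad h(D_i)\to M,\qquad\abs{\psi_i(x_i)}+\abs{\psi_i(y_i)}\to t.
\]
Then $M\ge C_*t+\eta$.

Take any points $z_i\in D_i$ at bounded distance from $\partial D_i$, and move them to the origin. The vertices of $D_i$, its mouths, and a possible site $y_*$ become infinitely far apart, and so do its nonadjacent sides. Along a subsequence, $D_i$ therefore converges to a half-plane or a corner $G$, and $\psi_i$ converges on $G$ to a bounded function $\phi$. At most one mouth or site $y_*$ remains in view, and none does if $G$ is a corner. By \eqref{4.3}, $\psi_i$ tends to zero at the sites off $S$ that are adjacent to $D_i$. Hence $\phi$ satisfies the hypotheses of Lemma~\ref{L2.3}.

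The sum over $1\le a\le R$ in the definition of the edge current is, up to sign, a difference of two values of $\Phi$. One is taken at a face touching the droplet from outside, and the other at a face at depth $R-1$. So \eqref{4.4} and \eqref{4.5} show that
\[
\abs{j_1}=\abs{j_2}=\abs\calJ,
\]
whichever points $z_i$ were chosen.

First let $z_i$ be a maximum point of $\abs{\psi_i}$ on $D_i$. Since $M>0$, \eqref{2.1} keeps it at bounded distance from $\partial D_i$. Then \eqref{2.2} gives $M^2\le2C_*\abs\calJ$. Next let $z_i=y_i$. Now $G$ is a half-plane and $\abs\sigma=\lim\abs{\psi_i(x_i)}$, so \eqref{2.3} gives $2\abs\calJ\le C_*t^2$. Thus $M\le C_*t$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4.1}]
Choose the parameters so that Lemmas~\ref{L4.2} and~\ref{L4.3} hold with $\eta=1/(64C_*^2)$, and so that $3\theta K^4\le\frac14$. We claim that for adjacent nodes $u,u'$,
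\begin{equation}\label{4.7}
h(u)\le C_1h(u')+\tfrac14m(u).
\end{equation}
If $u$ is a droplet, this follows from \eqref{4.6}.

Let $u$ be a tunnel site. Call its horizontal neighbors $z'$ and $z''$, with $z'$ on the side of $u'$. Its vertical neighbors lie off $S$, so the equation at $u$ and \eqref{4.3} give
\[
\abs{\psi(z'')}\le30\max(\abs{\psi(u)},\abs{\psi(z')})+3\theta K^4m(u).
\]
If $u'$ is a tunnel site, the maximum is at most $h(u')$. If $u'$ is a droplet, then $z'$ is a mouth whose other three neighbors lie in $u'$, and the equation at $z'$ bounds the maximum by $7h(u')$. This proves \eqref{4.7}.

Fix $v$. For $u\ne v$, apply \eqref{4.7} with $u'$ the neighbor of $u$ in the direction of $v$. This gives
\[
K^{-d(u,v)}h(u)\le\Bigl(\frac{C_1}K+\frac14\Bigr)m(v)\le\frac12m(v).
\]
As $m(v)$ is finite, the supremum defining it must be attained at $u=v$. That is, $m=h$. Now \eqref{4.7} gives $h(u)\le Bh(u')$, and \eqref{4.1} follows.

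With $m=h$, \eqref{4.6} gives the first inequality in \eqref{4.2}. The two faces next to the bond $xy$ touch $D$ from outside, so $\abs{J(x,y)}\le2\eta h(D)^2$ by \eqref{4.4}. This gives the second.
\end{proof}

\section{Proof of Theorem~2}\label{s5}

Fix $\lambda$, $n_0$, and $\eps$ as in Theorem~\ref{T4.1}. By Lemma~\ref{L3.1}, it suffices to prove (i)--(iii) for every $H\in\calN(U,\eps)$, where $U$ is the potential \eqref{3.1} of an arbitrary hierarchy.

\smallskip
{\it There are no eigenvalues in $I$, and $I\subset\sigma(H)$.} Let $\psi\neq0$ be admissible, and fix a node $v$. If $h(v)$ were zero, \eqref{4.1} and \eqref{4.3} would give $\psi=0$. So $h(v)>0$. For infinitely many $n$, the square $Q_n$ contains $v$ and has at least $A^{\ell_{n-1}}$ children. Their droplets are disjoint and lie within $d$-distance $4\ell_{n-1}$ of $v$. By \eqref{4.1} and \eqref{2.5},
\[
\norm\psi_2^2\ge A^{\ell_{n-1}}B^{-8\ell_{n-1}}h(v)^2=B^{\ell_{n-1}}h(v)^2.
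\]
Thus no nonzero admissible function is in $\ell^2$. In particular, $H$ has no eigenvalue in $I$.

Suppose that some $E\in I$ were in the resolvent set. Let $y_*$ be the midpoint of the right side of a member, and put $\psi=(H-E)^{-1}\delta_{y_*}$. Then $\psi(y_*)$ is real, so $\psi$ would be a nonzero admissible function in $\ell^2$. This proves (i).

\smallskip
{\it The spectrum in $I$ is singular.} Let $\Pi=1_I(H)$, so that $\norm{\Pi(H-E_0)\delta_z}\le\eps\norm{\Pi\delta_z}$. We have
\[
(H(z,z)-E_0)\delta_z=(H-E_0)\delta_z-\sum_{z'\sim z}H(z',z)\delta_{z'}.
\]
If $z$ is in no droplet, then $U(z)\ge20$, and applying $\Pi$ gives $\norm{\Pi\delta_z}\le\frac14\max_{z'\sim z}\norm{\Pi\delta_{z'}}$. Hence $\norm{\Pi\delta_z}\le4^{-t}$ when $z$ is at distance $t$ from the union of the droplets.

Let $\Lambda_n$ be the $\ell_n/2$-neighborhood of $Q_n$. Its number of sites is $N_n=e^{o(\ell_n)}$. Every droplet either lies in $Q_n$ or is at distance at least $\ell_n$ from $Q_n$. Let $\phi$ be a normalized eigenvector, with eigenvalue $e$, of the compression of $H$ to $\Lambda_n$. Then $(H-e)\phi$ lives on the sites just outside $\Lambda_n$, so
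\[
\norm{\Pi(H-e)\phi}\le CN_n2^{-\ell_n}.
\]
Let $X_n$ be the $2^{-\ell_n/2}$-neighborhood of the set of these eigenvalues. Expanding $\delta_z$ in the eigenvectors, we obtain for $z\in\Lambda_n$
\[
\norm{1_{I\setminus X_n}(H)\delta_z}\le CN_n^2\,2^{-\ell_n/2}.
\]
This is summable in $n$. So on $I$ all spectral measures are carried by $\liminf X_n$. That set has Hausdorff dimension zero, because $\sum_nN_n2^{-\alpha\ell_n/2}<\infty$ for every $\alpha>0$. Together with the absence of eigenvalues, this proves (ii).

\smallskip
{\it The spectrum in $I$ is simple.} Let $\mu_{z,z'}=\langle\delta_z,1_{(\cdot)}(H)\delta_{z'}\rangle$ and $\mu=\sum_z(1+\abs z)^{-4}\mu_{z,z}$. For $\mu$-a.e.\ $E$, the spectral multiplicity at $E$ is the rank of the positive semidefinite matrix $M_E(z,z')=\frac{d\mu_{z,z'}}{d\mu}(E)$. Its columns solve $H\psi=E\psi$. They are admissible, since $M_E(z,z)\le(1+\abs z)^4$.

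Fix a mouth $y$ and its adjacent tunnel site $x$. By \eqref{4.1}--\eqref{4.3}, the map $\psi\mapsto(\psi(x),\psi(y))$ is injective on the span of the columns. If the rank were larger than one, this map would be onto $\bbC^2$. We could then choose $\abs{\psi(x)}=\abs{\psi(y)}=1$ with $J(x,y)=\abs{H(x,y)}\ge\frac9{10}$. But \eqref{4.2} gives $\abs{J(x,y)}\le\frac12$. This proves (iii). \qed

\section{Application to Random and Quasiperiodic Operators}\label{s6}

The exceptional set of $\omega$ in Theorem~2 does not depend on the perturbation. So we may add any small random potential.

\begin{corollary}\label{C6.1}
Let $U_\omega$ be as in Theorem~2, and let $V$ be an independent i.i.d.\ potential with any law supported in $[-\eps,\eps]$. Then $H_0+U_\omega+V$ is an ergodic operator that almost surely has simple, purely singular continuous spectrum filling $I$.
\end{corollary}

\begin{proof}
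The product of an ergodic action and a Bernoulli shift is ergodic, and $H_0+U_\omega+V\in\calN(U_\omega,\eps)$.
\end{proof}

Thus the singular continuous case of Theorem~1 does occur for ergodic operators on $\bbZ^2$. If $T$ is itself a Bernoulli shift, the whole potential is a translation-covariant function of i.i.d.\ variables. If the law of $V$ has a bounded density, then the density of states is bounded by Wegner's estimate \cite{Weg}, although the spectral measures on $I$ are continuous and zero dimensional.

\begin{corollary}\label{C6.2}
Let $\alpha_1,\alpha_2\in\bbT^\nu$ generate a free ergodic action by translations. Then $L^\infty(\bbT^\nu;\bbR)$ contains an open ball of functions $g$ such that, for a.e.\ $\omega$, the operator
\[
H_0+g(\omega+x_1\alpha_1+x_2\alpha_2)
\]
has simple, purely singular continuous spectrum filling $I$.
\end{corollary}

\begin{proof}
Take the ball of radius $\eps$ about the function $f$ of Theorem~2.
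\end{proof}

No arithmetic condition on the frequencies is involved. Both corollaries remain true when $H_0$ is replaced by the magnetic Laplacian with any constant flux within $\eps$ of $2\pi/3$, rational or not.

\end{document}
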